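\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\sech}{sech}
\newcommand{\BR}{\mathbb R}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\mG}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[An index one minimal surface of genus three]{An index one minimal Heegaard surface of genus three in positive curvature}
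\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We construct a closed 3-manifold of positive sectional curvature that contains an embedded orientable minimal surface of index one and genus three. This disproves a conjecture of Schoen and shows that the genus bound of Ros is sharp in positive curvature.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}\label{S0}

A basic problem in the geometric approach to Heegaard theory is to determine how large the genus of an index one minimal surface can be. By a theorem announced by Pitts and Rubinstein and proved in \cite{KLS}, a strongly irreducible Heegaard surface is isotopic to a minimal surface of index at most one, apart from an alternative involving one-sided surfaces. Colding and Gabai \cite{CG} analyzed these minimal surfaces in a non-Haken hyperbolic 3-manifold and obtained a computable bound for the genus of its irreducible splittings. With Ketover they went on to classify the splittings \cite{CGK}.

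For the non-Haken manifolds of positive Ricci curvature the link between the two subjects is closer still. There every closed embedded orientable minimal surface is a Heegaard surface \cite{La}, \cite{MSY}, and the genus of those of index one is bounded by an absolute constant. The best bound is due to Ros \cite{R1}: in an orientable 3-manifold of nonnegative Ricci curvature, a closed orientable minimal surface of index one has genus at most three. By Ross \cite{Rs}, genus three is attained by the Schwarz P surface in a flat torus. Schoen conjectured that this cannot happen when the curvature is positive; see \cite{Ne} and \cite{Vi}.

\begin{conjecture}[Schoen]\label{schoen} In a closed 3-manifold of positive Ricci curvature, a closed embedded orientable minimal surface of index one has genus at most two.\end{conjecture}

Combined with min-max theory, the conjecture would show without Ricci flow that manifolds of positive Ricci curvature have Heegaard genus at most two, which is a consequence of Hamilton's theorem \cite{H1}. Viana \cite{Vi} proved it for spherical space forms with large fundamental group. In this paper we show that it is false, even for positive sectional curvature. Let $G=\{\pm1,\pm i,\pm j,\pm k\}$ act on the unit quaternions by left multiplication, and put $M=S^3/G$.

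\begin{theorem}\label{main} There is a nonempty open set of metrics of positive sectional curvature on $M$, each of which admits a closed embedded orientable minimal surface of genus three, index one and nullity zero.\end{theorem}

The theorem is assembled from two results about a singular metric.

\begin{theorem}\label{cone} There is a polyhedral metric $g_0$ on $M$ that is flat away from a graph $\mG$ and has cone angles less than $2\pi$ along the edges of $\mG$, such that $M\setminus\mG$ contains a closed embedded orientable minimal surface $\Sigma$ of genus three, index one and nullity zero.\end{theorem}

\begin{theorem}\label{smoothing} For each neighborhood $U$ of $\mG$ there is a smooth metric of nonnegative sectional curvature on $M$ that contains an isometric copy of $(M\setminus U,g_0)$.\end{theorem}

Together with the theorem of Ros, Theorem \ref{main} settles the genus problem in positive curvature.

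\begin{corollary}\label{sharp} The largest genus of a closed embedded orientable minimal surface of index one in a closed 3-manifold of positive Ricci curvature is exactly three. The same holds for positive sectional curvature.\end{corollary}

We will also see that our surface is a stabilized Heegaard surface.

\vskip8pt
The idea of the proof of Theorem \ref{cone} is as follows. Cut the P surface along the faces of its fundamental cube and reglue opposite faces with a quarter turn. The torus is replaced by $M$, with a cone metric of nonnegative curvature, and the surface is still minimal of genus three. It consists of three necks. Each neck has three potentially unstable deformations: one changes its size and two translate it sideways. The quarter turn couples the translations to stiff deformations of the other necks. The cone metric moves in a one parameter family, along which the necks lengthen. Long necks stabilize the translations, while short necks stabilize the deformations that shrink one neck and widen another. We exhibit a length for which both happen, so that only the simultaneous change of size remains unstable. By symmetry the proof reduces to inequalities on a flat rectangle, for a potential of which we need only three crude bounds. All numerical values below are values of elementary functions at explicit points.

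\vskip8pt
\noindent\emph{Comparison with earlier work.} Building a minimal surface by reflecting a quadrilateral in the walls of a tetrahedron goes back to Schwarz. Smyth \cite{Sm} treated general Euclidean tetrahedra, and Karcher, Pinkall and Sterling \cite{KPS} used this pattern of reflections in the round sphere. Studying the index through the Gauss map and through symmetry classes follows Montiel and Ros \cite{MR} and Ross \cite{Rs}. That nonnegatively curved polyhedral 3-manifolds can be smoothed is a theorem of Lebedeva, Matveev, Petrunin and Shevchishin \cite{LMPS}. We need the metric to be unchanged near $\Sigma$ and so give a direct construction. The new ingredients are the choice of cone metric and the estimates that use the quarter turn. In related directions, Caniato \cite{Ca} recently bounded the genus linearly by the index in positive Ricci curvature. Maximo, Reiser and Semola \cite{MRS} showed that in ambient dimension at least four, index one and positive Ricci curvature give no universal bound on the first Betti number.

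\vskip8pt
In \S\ref{basic} we fix notation. The metric $g_0$ and the surface $\Sigma$ are constructed in \S\ref{surface}. The estimates on the rectangle are in \S\ref{rectangle}, and they are used in \S\ref{index} to prove Theorem \ref{cone}. Theorem \ref{smoothing} is proved in \S\ref{smooth} and Theorem \ref{main} in \S\ref{proof}. In \S\ref{questions} we state what remains open.

\section{Basic definitions and facts}\label{basic}

\begin{definition} Let $\Sigma$ be a closed minimal surface with unit normal $N$ and second fundamental form $A$. Its \emph{index} and \emph{nullity} are those of the quadratic form
$$\mQ(u)=\int_\Sigma |\nabla u|^2-\big(|A|^2+\Ric(N,N)\big)u^2 .$$
If $\mQ$ is negative on some function and positive definite on a subspace of codimension one, then the index is one and the nullity is zero.\end{definition}

\begin{definition}\label{group} Let $W$ be the group of signed permutations of the coordinates of $\BR^4$. It has order $384$. Its \emph{chamber} is the tetrahedron
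$$\Delta=\{x\in S^3\,|\,x_1\ge x_2\ge x_3\ge x_4\ge0\},$$
with \emph{walls}
$$a:\ x_4=0,\qquad b:\ x_3=x_4,\qquad c:\ x_2=x_3,\qquad d:\ x_1=x_2 .$$
The same letters denote the reflections in the walls, which generate $W$. The dihedral angles of $\Delta$ are $\pi/4$ along $a\cap b$, $\pi/3$ along $b\cap c$ and $c\cap d$, and $\pi/2$ along the other three edges. The chambers $w\Delta$, $w\in W$, tile $S^3$, and $w\Delta$ meets $wr\Delta$ along the wall labeled $r$.\end{definition}

The group $G$ is a subgroup of $W$ that acts freely on $S^3$. The elements $i,j,k$ send $x$ to
$$(-x_2,x_1,-x_4,x_3),\qquad(-x_3,x_4,x_1,-x_2),\qquad(-x_4,-x_3,x_2,x_1).$$
Thus we have

\begin{lemma}\label{twist} For each partition of the four coordinates into two pairs, some element of $G$ interchanges the coordinates in each pair and changes exactly one sign in each pair.\qed\end{lemma}

We will also use three standard inequalities for $v\in H^1(0,h)$. They follow by minimizing with $v(h)$ fixed. For $\mu>0$ and $0<m<\pi/h$,
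\begin{align}
\int_0^h v'^2+\mu^2v^2&\ge \mu\tanh(\mu h)\,v(h)^2,\label{tanh}\\
\int_0^h v'^2+\mu^2v^2&\ge \mu\coth(\mu h)\,v(h)^2\quad\text{if }v(0)=0,\label{coth}\\
\int_0^h v'^2-m^2v^2&\ge m\cot(m h)\,v(h)^2\quad\text{if }v(0)=0.\label{cot}
\end{align}

\section{A minimal surface in a cone manifold}\label{surface}

\subsection{The Gauss map}

For $\pi/6<\beta<\pi/4$ define $\alpha\in(\pi/4,\pi/2)$ by $\sin\alpha\sin\beta=1/2$. Put
\begin{align*}
n_a&=(0,1,0),& n_b&=(\sin\beta,-\cos\beta,0),\\
n_c&=(\sin\alpha,0,-\cos\alpha),& n_d&=(0,0,1).
\end{align*}
Let $K\subset S^2$ be the quadrilateral on which all four functions $\la\cdot,n_r\ra$ are nonnegative. Its sides, in cyclic order, are $a,c,b,d$. The angle at $b\cap c$ is $2\pi/3$ and the other angles are right angles, so $\area(K)=\pi/6$.

Let $\xi$ be longitude, $\theta$ latitude and $\eta=\arsinh(\tan\theta)$. The round metric is $\sech^2\eta\,(d\xi^2+d\eta^2)$, and
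$$K=\{0\le\xi\le\beta,\ 0\le\eta\le Y(\xi)\},\qquad \sinh Y(\xi)=\tan\alpha\cos\xi .$$

Label the sides of the rectangle $R=[0,1]\times[0,h]$ by
$$a:\ x=0,\qquad b:\ x=1,\qquad c:\ y=h,\qquad d:\ y=0 .$$
There is a unique $h=h(\beta)$ for which a conformal homeomorphism $N:R\to K$ preserves the labels, and $h$ is continuous in $\beta$.

\begin{lemma}\label{modulus} There is a $\beta$ with $2/3<\beta<0.699$ and $h(\beta)=1.4$.\end{lemma}

\begin{proof} The function $x$ has Dirichlet energy $h$, and this is least among functions equal to $0$ on $a$ and $1$ on $b$. Restrict $x$ to the part of $K$ where $\eta\le Y(\beta)$ to get a lower bound. Compare with $\xi/\beta$ and use the concavity of $\arsinh$ to get an upper bound:
$$\frac{\arsinh(\tan\alpha\cos\beta)}{\beta}\le h\le\frac1{\beta^2}\int_0^\beta Y\le\frac1\beta\arsinh\Big(\frac{\tan\alpha\sin\beta}{\beta}\Big).$$
Here $\tan\alpha=(4\sin^2\beta-1)^{-1/2}$. At $\beta=2/3$ we have $\tan\alpha\cos\beta=1.0799\ldots$ and the left side is $1.405\ldots$. At $\beta=0.699$ we have $\tan\alpha\sin\beta/\beta=1.1364\ldots$ and the right side is $1.394\ldots$. \end{proof}

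Fix this $\beta$, so that $h=1.4$ from now on. Since $\beta>2/3$,
\begin{equation}\label{angles}
\sin\beta>0.618,\qquad\sin\alpha<0.81,\qquad \tan\alpha\cos\beta<1.08 .
\end{equation}
In particular $\alpha<\pi/3$.

Write the pulled back metric as $\rho\,(dx^2+dy^2)$, with $\rho=e^{2\omega}$, and define
$$V=2\rho,\qquad \bar V(y)=\int_0^1V(x,y)\,dx .$$
Then $\Delta\omega=-\rho$ and $\Delta N+VN=0$. Let $\zeta=x+iy$ and let $P=(1,h)$ be the corner $b\cap c$. By Schwarz reflection $\omega$ is smooth on $R\setminus\{P\}$ and extends evenly across each side. In a stereographic coordinate centered at $N(P)$, the map $N$ is the $4/3$ power of a holomorphic function with a simple zero at $P$. Hence
\begin{equation}\label{corner}
\omega-\tfrac13\log|\zeta-P|\quad\text{is $C^1$ near $P$.}
\end{equation}

\begin{proposition}\label{potential} We have $\int_RV=\pi/3$, $\ \bar V\ge0.37$ and $V\le1.0082$.\end{proposition}

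\begin{proof} The first statement says that $\area(K)=\pi/6$.

A point of $b$ at latitude $\theta$ has distance $\arcsin(\cos\theta\sin\beta)$ from the great circle containing $a$. On $b$ we have $\tan\theta\le\tan\alpha\cos\beta$, so by \eqref{angles}
$$\dist(a,b)\ge\arcsin\big(0.618/\sqrt{1+1.08^2}\big)>0.433 .$$
Each horizontal segment of $R$ maps to a path from $a$ to $b$. Therefore $\bar V\ge2(\int_0^1\sqrt\rho\,dx)^2\ge2(0.433)^2>0.37$. The upper bound takes two steps.

\vskip8pt
\noindent\emph{Step 1.} The maximum of $\omega$ is at the origin.

\vskip8pt
\noindent\emph{Proof of Step 1.} Both $\omega_x$ and $\phi=\la N,n_a\ra$ solve $\Delta u+Vu=0$. Both vanish on $a$ and have zero normal derivative on $c$ and $d$. For $\phi$ the latter holds because $n_a$ is orthogonal to $n_c$ and $n_d$. Moreover $\omega_x=0$ on $b$, while $\phi$ is positive off $a$ and vanishes to first order on $a$. So $q=\omega_x/\phi$ is smooth on $R\setminus\{P\}$, vanishes on $b$, and solves $\mathrm{div}(\phi^2\nabla q)=0$. By \eqref{corner} it is bounded above. Multiply the equation by $\chi^2q_+$, where $\chi$ is a cutoff function vanishing near $P$. There are no boundary terms, and
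$$\int\phi^2\chi^2|\nabla q_+|^2\le4\int\phi^2q_+^2|\nabla\chi|^2 .$$
Logarithmic cutoffs make the right side tend to zero. So $q_+$ is constant, hence zero, and $\omega_x\le0$. The same argument with $\la N,n_d\ra$ gives $\omega_y\le0$.\qed

\vskip8pt
\noindent\emph{Step 2.} At the origin $\sqrt\rho\le0.71$.

\vskip8pt
\noindent\emph{Proof of Step 2.} Regard $\xi+i\eta$ as a holomorphic function on $R$. Then $\eta=0$ on $d$ and $\eta_x=0$ on $a\cup b$. On $c$ the function $\eta$ is monotone. Since $Y'=-\tanh Y\tan\xi$ and $\tanh Y\le\sin\alpha$, its variation there is
$$Y(0)-Y(\beta)\le\sin\alpha\,\log(1/\cos\beta)<0.81\times0.268<0.22 .$$
Also $\int_d\eta_y=\int_d\xi_x=\beta$. Separation of variables gives
$$\eta=\beta y+\sum_{n\ge1}A_n\cos(n\pi x)\frac{\sinh n\pi y}{\sinh n\pi h},\qquad A_n=2\int_0^1\eta(x,h)\cos(n\pi x)\,dx .$$
Integration by parts shows $|n\pi A_n|\le0.44$. As $\sum_{n\ge1}1/\sinh(1.4\,n\pi)=0.0249\ldots$, we get
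$$\sqrt{\rho(0,0)}=\eta_y(0,0)\le0.699+0.44\times0.025=0.71 .$$
Hence $V\le2(0.71)^2=1.0082$.\end{proof}

\subsection{A minimal quadrilateral in a tetrahedron}

Define $X:R\to\BR^3$, up to translation, by
$$dX=\rho^{-1}(N_x\,dx-N_y\,dy).$$
Conformality of $N$ gives $N_{xy}=\omega_yN_x+\omega_xN_y$ and $N_{xx}-N_{yy}=2\omega_xN_x-2\omega_yN_y$. The first identity says that this form is closed and the second says that $X$ is harmonic. Thus $X$ is a conformal minimal immersion with unit normal $N$ and metric $\rho^{-1}(dx^2+dy^2)$, and
\begin{equation}\label{AV}
|A|^2\,d\area=V\,dx\,dy .
\end{equation}
By \eqref{corner}, $X$ is continuous at $P$.

Put $m_a=n_a$, $m_b=n_b$, $m_c=-n_c$ and $m_d=-n_d$. Along the side $r$ the inward conormal of $X$ is $m_r$. So that side lies in a plane $\{\ell_r=0\}$, where $\ell_r$ is an affine function with gradient $m_r$, and $X$ meets the plane orthogonally. Let $T=\{\ell_a,\ell_b,\ell_c,\ell_d\ge0\}$.

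\begin{lemma}\label{patch} The set $T$ is a tetrahedron. Its dihedral angles are $\beta$ along $a\cap b$, $\alpha$ along $c\cap d$, $\pi/3$ along $b\cap c$, and $\pi/2$ along the other edges. The map $X$ embeds $R$ in $T$, and the preimage of the wall $r$ is the side $r$. In particular $X(R)$ misses the edges $a\cap b$ and $c\cap d$.\end{lemma}

\begin{proof} The sides $a,b,c,d$ of $K$ are parametrized respectively by
\begin{gather*}
(\cos\theta,0,\sin\theta),\qquad(\cos\theta\cos\beta,\cos\theta\sin\beta,\sin\theta),\\
(\cos\alpha\cos\psi,\sin\psi,\sin\alpha\cos\psi),\qquad(\cos\xi,\sin\xi,0),
\end{gather*}
with parameters in subintervals of $[0,\pi/2)$. From this one reads off that $\la N,n_r\ra$ is strictly monotone on each side other than $r$. On each side $dX=\pm\rho^{-1}dN$, so $\ell_r\circ X$ is also strictly monotone on these sides. On the two sides adjacent to $r$ the signs give $d(\ell_r\circ X)=\rho^{-1}d\la N,n_r\ra$, so there $\ell_r\circ X$ increases away from $r$. Hence $\ell_r\circ X>0$ on $\partial R\setminus r$, and by the maximum principle on $R\setminus r$.

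So $T$ has nonempty interior. It is bounded because $m_b+\cos\beta\,m_a$ and $m_c+\cos\alpha\,m_d$ point in opposite directions. The dihedral angles are computed from the $m_r$.

To see that $X$ is injective, consider $F=(\ell_b,\ell_c)\circ X:R\to\BR^2$. Its Jacobian is a constant multiple of $\rho^{-1}\la N,N(P)\ra$. This does not vanish, as $K$ lies in the closed first octant and has positive first coordinate. The sides $b$ and $c$ map injectively to the two axes. Along the path $d\cup a$ from $b\cap d$ to $a\cap c$ the function $\ell_b\circ X$ is strictly increasing, and the interior of the path maps to the open quadrant. Thus $F|\partial R$ is a simple closed curve, and $F$ is injective by degree theory.\end{proof}

\subsection{The closed surface}

Identify $\Delta$ with $T$ by a homeomorphism that preserves the labels, and transport the metric of $T$ by $W$. This gives a polyhedral metric on $S^3$. The dihedral angles of $T$ and $\Delta$ agree except along $a\cap b$ and $c\cap d$. So the metric is smooth and flat away from the translates of these two edges, where the cone angles are $8\beta<2\pi$ and $6\alpha<2\pi$. Let $g_0$ and $\mG$ be the induced metric and singular graph in $M$.

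Let $\hat\Sigma=\bigcup_{w\in W}wX(R)$. By Lemma \ref{patch} it is a closed connected embedded surface that misses the singular edges. By Schwarz reflection it is smooth and minimal except possibly at the translates of $X(P)$. There six quadrilaterals fit together to form a disc with conformal coordinate $z=(P-\zeta)^{2/3}$. The immersion is continuous, hence harmonic, across $z=0$, and \eqref{corner} shows that its differential does not vanish there. So $\hat\Sigma$ is smooth everywhere.

The normal $N$ is tangent to the wall $r$ along the side $r$, so it extends to a $W$-invariant unit normal. Therefore $\Sigma=\hat\Sigma/G$ is a two-sided, hence orientable, embedded minimal surface in $M\setminus\mG$. It consists of $48$ quadrilaterals, each of total Gauss curvature $-\pi/6$. Thus $\chi(\Sigma)=-4$ and $\Sigma$ has genus three.

\section{Estimates on a rectangle}\label{rectangle}

\begin{definition} Put $\Lambda=1.01$. A function $V$ on $R$ is \emph{admissible} if
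$$0\le V\le\Lambda,\qquad\bar V\ge0.37,\qquad\int_RV\le1.049 .$$
\end{definition}

In this section $V$ is any admissible function and $\mQ(u)=\int|\nabla u|^2-Vu^2$. We bound $\mQ(u)$ below in terms of the values of $u$ on the side $c$. Norms of boundary values are $L^2$ norms.

\begin{lemma}\label{dirichlet} Let $u\in H^1(R)$ and $\psi=u|c$.
\begin{enumerate}
\item If $u=0$ on $d$, or if $\int_Ru=0$, then $\mQ(u)\ge0$.
\item If $u=0$ on $a$ or on $b$, then $\mQ(u)\ge1.12\,\|\psi\|^2$.
\item If $u=0$ on $d$ and on one of $a,b$, then $\mQ(u)\ge1.29\,\|\psi\|^2$ and $\mQ(u)\ge(\int\psi)^2/0.67$.
\end{enumerate}\end{lemma}

\begin{proof} Here we use only $V\le\Lambda$. For (1), the relevant eigenvalues of the Laplacian are $(\pi/2h)^2=1.25\ldots$ and $(\pi/h)^2$, and both exceed $\Lambda$.

For (2) and (3) we may assume that $u=0$ on $b$. Expand $u$ in the orthonormal functions $\sqrt2\cos((n+\frac12)\pi x)$, $n\ge0$, and apply \eqref{tanh} or \eqref{coth} with $\mu_n^2=(n+\frac12)^2\pi^2-\Lambda$. The resulting constants increase with $n$. We have $\mu_0=1.2072\ldots$, $\mu_1>4.6$, and
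$$\mu_0\tanh(\mu_0h)=1.127\ldots,\qquad\mu_0\coth(\mu_0h)=1.292\ldots .$$
This gives the bounds by $\|\psi\|^2$. The squared coefficients of the constant function $1$ sum to one, and the first is $8/\pi^2$. So in (3) the Cauchy--Schwarz inequality gives
$$\Big(\int\psi\Big)^2\le\Big(\frac{8/\pi^2}{1.29}+\frac{1-8/\pi^2}{4.6}\Big)\mQ(u)\le0.67\,\mQ(u).\qedhere$$
\end{proof}

For the two modes on which $\mQ$ can be negative we must use the other bounds on $V$. For $0<\theta<1$ we have $(u_0+u_1)^2\ge\theta u_0^2-\frac{\theta}{1-\theta}u_1^2$. Multiply this by $\Lambda-V$, which lies in $[0,\Lambda]$. If $u=u_0+u_1$ and $\int u_0u_1=0$, we obtain
\begin{equation}\label{split}
\int Vu^2\le\int\big((1-\theta)\Lambda+\theta V\big)u_0^2+\frac{\Lambda}{1-\theta}\int u_1^2 .
\end{equation}
Put $P_\theta=(1-\theta)\Lambda+\theta\bar V$, a function on $[0,h]$.

\begin{lemma}\label{ode} For $v\in H^1(0,h)$,
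\begin{align*}
\int_0^hv'^2-P_{7/8}v^2&\ge-4.2\,v(h)^2,\\
\int_0^hv'^2+\big(\tfrac{\pi^2}{16}-P_{3/4}\big)v^2&\ge-0.41\,v(h)^2 .
\end{align*}
If $v(0)=0$, then the second integral is at least $0.51\,v(h)^2$.\end{lemma}

\begin{proof} Let $(\theta,k)$ be $(7/8,0)$ or $(3/4,\pi/4)$. Let $V^*$ equal $\Lambda$ on $[0,0.83]$ and $0.37$ on $(0.83,h]$, and put $P^*=(1-\theta)\Lambda+\theta V^*$. Let $p^*$ solve
$$(p^*)'=(p^*)^2+P^*-k^2,\qquad p^*(0)=0 .$$

In the first case $p^*(0.83)=\sqrt\Lambda\tan(0.83\sqrt\Lambda)=1.1080\ldots$, and $P^*=0.45$ on the remaining interval, which has length $0.57$. So
$$p^*(h)=\sqrt{0.45}\,\tan\Big(\arctan\frac{p^*(0.83)}{\sqrt{0.45}}+0.57\sqrt{0.45}\Big).$$
The argument of the tangent is $1.408\ldots<\pi/2$, and $p^*(h)=4.10\ldots<4.2$.

In the second case put $m=\sqrt{\Lambda-\pi^2/16}=0.6270\ldots$. Then $p^*(0.83)=m\tan(0.83\,m)=0.3593\ldots$, and $P^*-k^2=-0.0868\ldots$ on the remaining interval. There $0<(p^*)'<0.082$ as long as $p^*\le0.41$. Hence $p^*(h)<0.36+0.57\times0.082<0.41$.

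In both cases $p^*$ is increasing and $p^*(y)\ge0.39\min(y,0.83)$. Let $E(y)=\int_0^y(V^*-\bar V)$. The integrand lies in $[0,0.64]$ up to $y=0.83$ and is nonpositive afterwards. Also $E(h)\ge0$, since $\int V^*=1.0492$. Therefore
$$0\le E(y)\le0.64\min(y,0.83)\le2p^*(y).$$
So $p=p^*-\theta E$ satisfies $|p|\le p^*$, and consequently $p'\ge p^2+P_\theta-k^2$. This gives
$$(pv^2)'\ge(P_\theta-k^2)v^2+p^2v^2+2pvv'\ge(P_\theta-k^2)v^2-v'^2 .$$
Integrate and use $p(0)=0$ and $p(h)\le p^*(h)$ to get the two inequalities. The last statement follows from $P_{3/4}\le\Lambda$ and \eqref{cot}, as $m\cot(mh)=0.520\ldots$.\end{proof}

\begin{lemma}\label{free} Every $u\in H^1(R)$ satisfies $\mQ(u)\ge-4.2\,(\int_cu)^2$.\end{lemma}

\begin{proof} Let $u_0(y)=\int_0^1u\,dx$ and $u_1=u-u_0$. The Dirichlet integral of $u$ is the sum of those of $u_0$ and $u_1$. Apply \eqref{split} with $\theta=7/8$. The terms in $u_1$ have nonnegative sum because $8\Lambda<\pi^2$. Lemma \ref{ode} bounds the terms in $u_0$.\end{proof}

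Reflect $R$ and $V$ in the sides $b$ and $d$ to obtain the \emph{block} $B=[0,2]\times[-h,h]$.

\begin{lemma}\label{block} Let $u\in H^1(B)$ vanish on $x=2$. Put $\psi_\pm=u(\cdot,\pm h)$ and $t_\pm=\int_0^2\psi_\pm\cos(\pi x/4)\,dx$. Then
$$\mQ(u)\ge0.05\,(t_+^2+t_-^2)-0.92\,t_+t_-+1.15\sum_\pm\big(\|\psi_\pm\|^2-t_\pm^2\big).$$\end{lemma}

\begin{proof} Expand $u=\sum_{n\ge0}v_n(y)\cos((2n+1)\pi x/4)$. These cosines are orthonormal on $[0,2]$. Let $u_0$ be the first term and apply \eqref{split} with $\theta=3/4$. Since $V(2-x,y)=V(x,y)$ and $\cos^2(\pi x/4)+\cos^2(\pi(2-x)/4)=1$, we have $\int_0^2V\cos^2(\pi x/4)\,dx=\bar V(|y|)$. Therefore $\mQ(u)$ is at least
$$\int_{-h}^hv_0'^2+\big(\tfrac{\pi^2}{16}-P_{3/4}(|y|)\big)v_0^2+\sum_{n\ge1}\int_{-h}^hv_n'^2+\big(\tfrac{(2n+1)^2\pi^2}{16}-4\Lambda\big)v_n^2 .$$
Split each $v_n$ into its even and odd parts. By Lemma \ref{ode} the first integral is at least
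$$-0.82\Big(\frac{t_++t_-}2\Big)^2+1.02\Big(\frac{t_+-t_-}2\Big)^2=0.05\,(t_+^2+t_-^2)-0.92\,t_+t_- .$$
For $\mu^2=9\pi^2/16-4\Lambda$ we have $\mu\tanh(\mu h)=1.153\ldots$. So by \eqref{tanh} the $n$th integral is at least $1.15\,(v_n(h)^2+v_n(-h)^2)$.\end{proof}

\section{The index}\label{index}

A function $u$ on $\hat\Sigma$ is a family of functions $u_w=u\circ w\circ X$ on $R$, with $u_w=u_{wr}$ on the side $r$. For an admissible $V$ put $\hat\mQ(u)=\sum_w\mQ(u_w)$. This form is $W$-invariant. For the potential of Proposition \ref{potential} it is the second variation form of $\hat\Sigma$, by \eqref{AV} and the conformal invariance of the Dirichlet integral.

\begin{proposition}\label{positive} Let $V$ be admissible. If $u$ is a smooth $G$-invariant function on $\hat\Sigma$ and $\sum_w\int_Ru_w\,dx\,dy=0$, then $\hat\mQ(u)\ge0$.\end{proposition}

\begin{proof} Write $u=\sum_Iu^I$, where $I\subset\{1,2,3,4\}$ and $u^I$ is odd under the sign changes of the coordinates in $I$ and even under the others. The decomposition is orthogonal for $\hat\mQ$. Since $-1\in G$, only sets $I$ of even cardinality occur. Each $u^I$ is invariant under those elements of $G$ whose underlying permutation preserves $I$. We treat the components separately.

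\vskip8pt
\noindent\emph{Case 1.} $|I|=4$.

\vskip8pt
Each $u^I_w$ vanishes on $a$, so Lemma \ref{dirichlet}(2) applies.

\vskip8pt
\noindent\emph{Case 2.} $I=\emptyset$.

\vskip8pt
The function $u^\emptyset$ is invariant under $G$ and all sign changes. These generate a normal subgroup of $W$ with quotient the symmetric group $S_3$. In the quotient $a$ is trivial, $b$ and $d$ become the same transposition $\tau$, and $c$ becomes another transposition $\sigma$. So $u^\emptyset$ is a function from $R$ to the right regular representation of $S_3$, whose values are fixed by $\tau$ on $b\cup d$ and by $\sigma$ on $c$. Decompose this representation orthogonally into irreducibles.

The component in the trivial representation has integral zero by hypothesis. The component in the sign representation vanishes on $d$. Lemma \ref{dirichlet}(1) applies to both.

In a two-dimensional summand $\tau$ and $\sigma$ are reflections in lines that meet at angle $\pi/3$. Let $f$ and $g$ be the components along and across the line of $\tau$. Then $g=0$ on $b\cup d$, and for a suitable choice of sign $g=\sqrt3f$ on $c$. Lemmas \ref{free} and \ref{dirichlet}(3) give
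$$\mQ(f)+\mQ(g)\ge\Big(\frac3{0.67}-4.2\Big)\Big(\int_cf\Big)^2\ge0 .$$

\vskip8pt
\noindent\emph{Case 3.} $|I|=2$.

\vskip8pt
Decompose $u^I$ further so that the interchange of the two coordinates in $I$ acts by a sign $s$, and the interchange of the other two acts by a sign $s'$. The element of $G$ given by Lemma \ref{twist} then acts by $-ss'$. Hence only components with $ss'=-1$ occur. This is where the quarter turn is used.

Such a component is determined by its values on the region where all coordinates are nonnegative and each of the two pairs is in a prescribed order. The region consists of six chambers. To label a chamber, list the coordinates in decreasing order and write $p$ for those in $I$ and $q$ for the others. The wall $d$ interchanges the first two letters, $c$ the middle two and $b$ the last two, while $a$ changes the sign of the last coordinate. This gives the following table.
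$$\begin{array}{c|cccc}
 &a&b&c&d\\ \hline
ppqq&+&s'&pqpq&s\\
pqpq&+&pqqp&ppqq&qppq\\
pqqp&-&pqpq&s'&qpqp\\
qppq&+&qpqp&s&pqpq\\
qpqp&-&qppq&qqpp&pqqp\\
qqpp&-&s&qpqp&s'
\end{array}$$
A word names the chamber adjacent across that side. A sign is the parity of the function across that side, so the function vanishes there when the sign is negative. We must show that the sum $S$ of the six values of $\mQ$ is nonnegative.

The four middle chambers form a block $B$, with $pqpq$ and $pqqp$ at the top left and top right, and $qppq$ and $qpqp$ at the bottom left and bottom right. The function vanishes on $x=2$. The chamber $ppqq$ is attached along the left half of the top, and $qqpp$ along the right half of the bottom. We use the notation of Lemma \ref{block}. Note that
$$\int_0^1\cos^2\frac{\pi x}4\,dx=\frac12+\frac1\pi<0.8184,\qquad\int_1^2\cos^2\frac{\pi x}4\,dx=\frac12-\frac1\pi<0.1817 .$$

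Suppose first that $s=1$ and $s'=-1$. Then $\psi_+=0$ on $[1,2]$. The function on $ppqq$ vanishes on $b$, so by Lemma \ref{dirichlet} this chamber contributes at least $1.12\,\|\psi_+\|^2$. The function on $qqpp$ vanishes on $a$ and $d$, so that chamber contributes at least $1.29\int_1^2\psi_-^2$. By the Cauchy--Schwarz inequality,
\begin{align*}
(1.15+1.12)\|\psi_+\|^2&\ge\frac{2.27}{0.8184}\,t_+^2\ge(1.15+1.6)\,t_+^2,\\
1.15\,\|\psi_-\|^2+1.29\int_1^2\psi_-^2&\ge\Big(\frac{0.8184}{1.15}+\frac{0.1817}{2.44}\Big)^{-1}t_-^2\ge(1.15+0.12)\,t_-^2 .
\end{align*}
With Lemma \ref{block} this gives
$$S\ge1.65\,t_+^2-0.92\,t_+t_-+0.17\,t_-^2\ge0,$$
since $4\times1.65\times0.17=1.122>0.92^2$.

Now suppose that $s=-1$ and $s'=1$. Then $\psi_-=0$ on $[0,1]$. The function on $ppqq$ vanishes on $d$, so its contribution is nonnegative. The function on $qqpp$ vanishes on $a$, so its contribution is at least $1.12\,\|\psi_-\|^2$. We have $\|\psi_+\|^2\ge t_+^2$ and
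$$(1.15+1.12)\|\psi_-\|^2\ge\frac{2.27}{0.1817}\,t_-^2\ge(1.15+11)\,t_-^2 .$$
Hence $S\ge0.05\,t_+^2-0.92\,t_+t_-+11\,t_-^2\ge0$.\end{proof}

\noindent\emph{Proof of Theorem \ref{cone}.} The metric and the surface were constructed in \S\ref{surface}. Let $V$ be the potential of Proposition \ref{potential}. Then $1.001\,V$ is admissible. Functions on $\Sigma$ are $G$-invariant functions on $\hat\Sigma$. Apply Proposition \ref{positive} to $1.001\,V$. It shows that on a subspace of codimension one the second variation of $\Sigma$ is at least $0.001\int_\Sigma|A|^2u^2$. As $A$ vanishes at only finitely many points, the second variation is positive definite on that subspace. It is negative on the constants. So $\Sigma$ has index one and nullity zero.\qed

\section{Smoothing the cone metric}\label{smooth}

\noindent\emph{Proof of Theorem \ref{smoothing}.} We modify the metric of the chamber $T$ near the two disjoint edges $e=a\cap b$ and $e'=c\cap d$, so that it extends by reflection to a smooth metric. Consider $e$ first. One end of $e$ is the vertex $a\cap b\cap c$. At the other end $e$ meets the wall $d$ orthogonally. Let $C_T$ be the trihedral cone bounded by the planes of $a,b,c$ that contains $T$.

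\vskip8pt
\noindent\emph{Step 1.} The cone $C_T$ is a chamber of a convex graph in $\BR^4$.

\vskip8pt
The group $\Gamma=\la a,b,c\ra$ acts on $\BR^3$ as a finite reflection group. Let $C$ be its fundamental cone, and let $v$ be the unit vector on the edge $b\cap c$ of $C$. For $k>0$ put
$$f(x)=k\max_{\gamma\in\Gamma}\la\gamma v,x\ra .$$
This function is convex and $\Gamma$-invariant, and it equals $k\la v,x\ra$ on $C$. So its graph over $C$ is a flat trihedral cone. If $\nu,\nu'$ are unit conormals of walls of $C$, their inner product in the metric of the graph is $\la\nu,\nu'\ra-\lambda\la\nu,v\ra\la\nu',v\ra$, where $\lambda=k^2/(1+k^2)$. As $v$ lies in $b$ and $c$, the dihedral angles along $b\cap c$ and $a\cap c$ remain $\pi/3$ and $\pi/2$. The angle along $a\cap b$ has cosine
$$\cos(\pi/4)\,(1-\lambda/3)^{-1/2},$$
and so takes every value in $(\pi/6,\pi/4)$. Choose $k$ so that it equals $\beta$. Then the graph over $C$ is isometric to $C_T$.

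\vskip8pt
\noindent\emph{Step 2.} Mollification changes this chamber only near its edge $a\cap b$.

\vskip8pt
Let $f_\epsilon$ be the convolution of $f$ with a radial mollifier supported in the $\epsilon$-ball. It is smooth, convex and $\Gamma$-invariant. By the Gauss equation its graph $Z_\epsilon$ has nonnegative sectional curvature.

Write $x=(x',z)$, where $z$ is the signed distance from the wall $a$. At a point of $C$ off the ray $a\cap b$, the stabilizer lies in $\la b,c\ra$ or in $\la a,c\ra$. So the maximum defining $f$ is attained only by $v$ and possibly $av$. Each of the other linear functions is smaller by at least a fixed multiple of the distance to the ray. Hence near the points of $C$ outside an $O(\epsilon)$-neighborhood of the ray,
$$f=\la L,x'\ra+k'|z|,\qquad f_\epsilon=\la L,x'\ra+\varphi(z),$$
where $L$ and $k'$ are constant and $\varphi(z)=k'|z|$ for $|z|\ge\epsilon$.

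The graphs of both of these functions are Riemannian products of the plane $\Pi=\{(x',0,\la L,x'\ra)\}$ with a curve in $\Pi^\perp$. Identify them by the identity on $\Pi$ and by arclength on the curves, measured from $z=0$. This is an isometry that moves points by $O(\epsilon)$. It preserves the wall $a$. It preserves the wall $c$, because the reflection $c$ preserves $\Pi$ and fixes $\Pi^\perp$ pointwise. On $z\ge\epsilon$ it is a translation of the flat sheet. In the region under consideration the wall $b$ lies in $z\ge\epsilon$, so it is taken into a parallel plane. The three image planes therefore bound a congruent copy of $C_T$. Thus outside $O(\epsilon)$-neighborhoods of their edges $a\cap b$, the chamber of $Z_\epsilon$ and the cone $C_T$ are isometric, by an isometry that preserves the walls.

\vskip8pt
\noindent\emph{Step 3.} Gluing.

\vskip8pt
Near the ray $a\cap b$ and away from the origin, $f$ is the sum of a linear function of the coordinate along the ray and a function of the two transverse coordinates. For small $\epsilon$ the same holds for $f_\epsilon$. So there $Z_\epsilon$ is the Riemannian product of a surface with an interval. The direction of the interval lies in $\Pi$, so the isometry of Step 2 takes it to the direction of $e$. Consequently, near $e$ the wall $d$ of $T$ corresponds to a cross section of this product.

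Cut the chamber of $Z_\epsilon$ along that cross section, and use it to replace a small neighborhood of $e$ in $T$. The new metric extends smoothly under reflection in $a$, $b$ and $c$, since $Z_\epsilon$ is smooth. It extends smoothly under reflection in $d$, since it is a product there.

\vskip8pt
The edge $e'$ is treated in the same way after interchanging $a$ with $d$ and $b$ with $c$. Now $\Gamma$ is the symmetric group on four letters. The cosine in Step 1 becomes $\cos(\pi/3)(1-2\lambda/3)^{-1/2}$, so the angle takes every value in $(\pi/6,\pi/3)$. By \eqref{angles} this includes $\alpha$.

The modified chamber is again a tetrahedron with labeled walls. Its $384$ copies form a smooth Riemannian manifold of nonnegative sectional curvature that is $W$-equivariantly homeomorphic to $S^3$. The quotient by $G$ is homeomorphic, hence diffeomorphic, to $M$. For small $\epsilon$ it contains $(M\setminus U,g_0)$.\qed

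\section{Proof of Theorem \ref{main}}\label{proof}

By Theorems \ref{cone} and \ref{smoothing} there is a smooth metric $g_1$ of nonnegative sectional curvature on $M$ in which $\Sigma$ is minimal of index one and nullity zero. Let $g(t)$ be the Ricci flow with $g(0)=g_1$. It converges smoothly to $g_1$ as $t\to0$.

Hamilton \cite{H2} proved that for a Ricci flow on a closed 3-manifold starting at nonnegative sectional curvature, one of the following holds for small $t>0$: the metric is flat, it has a parallel line field, or it has positive sectional curvature. The first two alternatives would give a nonzero parallel 1-form on the universal cover $S^3$. Such a form is exact and so has a zero, which is impossible. Hence $g(t)$ has positive sectional curvature.

The Jacobi operator of $\Sigma$ is invertible. By the implicit function theorem, every metric close to $g_1$ admits a minimal surface that is a small normal graph over $\Sigma$; see \cite{Wh}. This surface is embedded and orientable of genus three. The eigenvalues of its Jacobi operator vary continuously, so it has index one and nullity zero. The metrics near $g_1$ that have positive sectional curvature form an open set, which contains $g(t)$ for small $t>0$.\qed

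\vskip10pt
Corollary \ref{sharp} now follows from \cite{R1}, since a closed 3-manifold of positive Ricci curvature is orientable by \cite{H1}.

\begin{remark} The Heegaard surface $\Sigma$ is stabilized. Indeed, $X(R)$ cuts off a corner from the wall $d$ of $T$. Eight copies of this corner form a compressing disc for $\hat\Sigma$ centered in the direction $(1,1,0,0)$. In the same way six copies of a corner of the wall $a$ form a compressing disc on the other side, centered in the direction $(1,1,1,0)$. The stabilizers of these discs have fixed points, so both discs embed in $M$. The boundary of the second disc crosses the translates of the first that are centered at $(1,1,0,0)$, $(1,0,1,0)$ and $(0,1,1,0)$, once each. These three points lie in different $G$-orbits. So in $M$ the two boundaries meet exactly once.\end{remark}

\section{Towards the three-sphere}\label{questions}

The proof uses the topology of $M$ in an essential way, through Lemma \ref{twist}, and our metrics are far from round. Theorem \ref{main} therefore leaves open the following.

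\begin{question} Does $S^3$ carry a metric of positive Ricci curvature with an index one minimal surface of genus three? Does Conjecture \ref{schoen} hold for all metrics of constant curvature?\end{question}

We also do not claim that $\Sigma$ has least area among the minimal surfaces of index one. For the application to Heegaard genus a weaker statement than Conjecture \ref{schoen} would suffice.

\begin{question} In a closed 3-manifold of positive Ricci curvature, does a two-sided closed embedded minimal surface of least area have genus at most two?\end{question}

By Theorem \ref{main}, a positive answer has to use more than the index.

\end{document}
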